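\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\st}{st}

\title{Associated Varieties with Factorially Many Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borho--Brylinski and Joseph conjectured that a simple highest weight $\mathfrak{sl}_n$-module has an irreducible associated variety. We show that the largest number of components is in fact $(n!)^{1/2-o(1)}$. More generally, for a nilpotent orbit with $f$ orbital varieties, $f^{1-o(1)}$ of them occur in a single associated variety as soon as $f$ is superexponential in $n$. Moreover, almost every simple module in the principal block has at least $n^{cn}$ components. We obtain the corresponding results for characteristic varieties of Schubert varieties, and for the transition matrices between the Kazhdan--Lusztig basis of a Specht module and its Springer and $p$-Kazhdan--Lusztig bases. The proofs rest on a construction which turns paths in the $W$-graph into decomposition numbers of perverse sheaves.
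\end{abstract}

\section{Introduction}

Let $B$ be the group of upper triangular matrices in $G=GL_n(\C)$. For $y\in S_n$, let $\IC_y(\Bbbk)$ be the intersection cohomology complex of the Schubert variety $\overline{ByB/B}$ with coefficients in $\Bbbk$. We write $m_{x,y}$ for the multiplicity of the conormal variety of the cell $BxB/B$ in the characteristic cycle of $\IC_y(\Q)$. Fix a prime $p$. The \emph{decomposition number} $d_{x,y}$ is the multiplicity of $\IC_x(\F_p)$ as a composition factor of the perverse sheaf $\IC_y(\Z_p)\otimes^L\F_p$ (see \cite{Ju}). Vilonen and Williamson \cite[Theorem~2.1]{VW} proved that
\begin{equation}\label{eq:VW}
m_{x,y}\geq d_{x,y}.
\end{equation}

Under the Robinson--Schensted correspondence, a right Kazhdan--Lusztig cell of $S_n$ is the set of permutations with a given $P$ symbol. If this symbol has shape $\la$, the size of the cell is the number $f^\la\leq\sqrt{n!}$ of standard tableaux of shape $\la$. Kazhdan and Lusztig \cite{KL80} conjectured that $(m_{x,y})$ is the identity matrix. Borho--Brylinski \cite{BB} and Joseph \cite{J} expected this at least within each cell, which amounts to the irreducibility of the associated varieties of simple highest weight modules. Counterexamples were found by Kashiwara--Saito \cite{KS} in $S_8$ and by Williamson \cite{W15} in $S_{12}$, respectively. Lanini and McNamara \cite{LM} then showed that every singularity of a type~A Schubert variety occurs within some right cell.

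One could still hope that these matrices are sparse, so that an associated variety is a small union of orbital varieties. Our main result is that, on a logarithmic scale, the trivial upper bounds are attained. All logarithms are natural.

\begin{Theorem}\label{thm:main}
There is a constant $\gamma$, depending only on $p$, such that for all $n\geq1$:
\begin{enumerate}\itemsep=0pt
\item[$1)$] there is $y\in S_n$ such that $d_{x,y}\neq0$ for at least $\bigl(n/(\gamma\log(n+1))\bigr)^n$ elements $x\in S_n$;
\item[$2)$] in every right cell $\Gamma\subseteq S_n$ there is $y$ such that the number of $x\in\Gamma$ with $d_{x,y}\neq0$ is at least
\[
\frac{|\Gamma|}{\bigl(\gamma\,(1+\frac1n\log|\Gamma|)\bigr)^{3n}}.
\]
\end{enumerate}
Both statements also hold with $d_{y,x}$ in place of $d_{x,y}$.
\end{Theorem}

The first bound is $(n!)^{1-o(1)}$. The second is $|\Gamma|^{1-o(1)}$ whenever $|\Gamma|^{1/n}\to\infty$, and so it is $(n!)^{1/2-o(1)}$ for the largest cells. Our second result says that factorial growth is also the typical behaviour.

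\begin{Theorem}\label{thm:typical}
There is a constant $c>0$, depending only on $p$, such that the following holds for a proportion of $y\in S_n$ tending to $1$: the right cell of $y$ contains at least $n^{cn}$ elements $x$ with $d_{x,y}\geq n^{cn}$. The same is true with $d_{y,x}$ in place of $d_{x,y}$.
\end{Theorem}

By \eqref{eq:VW}, both theorems hold for $m_{x,y}$ as well.

The only input we need about the prime $p$ is a single non-zero off-diagonal decomposition number. In Section~\ref{sec:cosets} we show that a copy of such an example, glued to a permutation along two adjacent entries, allows one to move along an edge of the $W$-graph, and that this can be repeated. In Section~\ref{sec:patterns} we use bubble sort and the interval pattern embeddings of Woo--Yong \cite{WY} to find paths of length $o(n)$ from one permutation to $(n!)^{1-o(1)}$ others. Section~\ref{sec:RS} passes to cells and proves Theorem~\ref{thm:typical}.

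Products of the known examples give only exponentially many non-zero entries in a column, and we are not aware of a superexponential bound in the literature. The closest precursor of Theorem~\ref{thm:typical} is the theorem of Baine and Tubbenhauer \cite{BT} that almost every $\IC_y(\Z)$ has $p$-torsion in its stalks or costalks. They find a fixed example inside a random permutation by using a parabolic subgroup. We need $cn\log n$ independent copies of it, all within one cell. The use of positivity and $W$-graphs to compare these bases goes back to Williamson \cite{W15}.

Section~\ref{sec:applications} contains the applications to associated varieties and to bases of Specht modules. Two questions remain open. Our constant $c$ is very small, and we do not know whether a typical $y$ attains the exponent of Theorem~\ref{thm:main}. Also, Theorem~\ref{thm:main}(2) does not determine the exponent for shapes with a bounded number of rows.

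\section{Decomposition numbers and double cosets}\label{sec:cosets}

We write permutations in one line notation. We say that $w$ has a \emph{descent} at $i$ if $ws_i<w$, and an \emph{ascent} otherwise. To a complex $\mathcal F$ on $G/B$ with field coefficients, constructible for the Schubert stratification, we attach its class
\[
\sum_x(-1)^{\ell(x)}\chi(\mathcal F_x)\,x\in\Z[S_n].
\]
Convolution of $B$-equivariant complexes corresponds to the product of classes. Let $C_w$ and $D_w$ be the classes of $\IC_w(\Q)$ and $\IC_w(\F_p)$. These are two bases of $\Z[S_n]$, and
\[
C_y=\sum_{x\leq y}d_{x,y}D_x,\qquad d_{y,y}=1,\qquad d_{x,y}=d_{x^{-1},y^{-1}}.
\]
Within a standard parabolic subgroup, these elements and numbers are the products of the ones for its symmetric group factors. Let $[h:D_x]$ be the coefficient of $D_x$ in $h$. We write $h\geq h'$ if $[h:D_x]\geq[h':D_x]$ for all $x$. Thus $C_y\geq0$.

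For $x<y$, let $\mu(x,y)=\mu(y,x)$ be the coefficient of $q^{(\ell(y)-\ell(x)-1)/2}$ in the Kazhdan--Lusztig polynomial $P_{x,y}(q)$. It is zero for all other pairs. These are the edge weights of the $W$-graph. For a simple reflection $s$ we have $C_s=D_s=s-1$ and, by \cite[Section~2.3]{KL79},
\begin{equation}\label{eq:KL}
C_y(s-1)=\sum_{xs<x}\mu(x,y)C_x\quad\text{if }ys>y,\qquad C_y(s-1)=-2C_y\quad\text{if }ys<y.
\end{equation}
Statements about right multiplication have left-handed versions, which we use freely.

Let $W_I,W_J$ be standard parabolic subgroups of $S_n$, and let $u$ be minimal in $W_IuW_J$. Let $\res\colon\Z[S_n]\to\Z[W_IuW_J]$ be the projection killing all permutations outside the double coset. A double coset is a Bruhat interval. Hence, if every permutation occurring in $h$ is less than or equal to some element of $W_IuW_J$, then
\begin{equation}\label{eq:res}
\res h=\sum_{x\in W_IuW_J}[h:D_x]\res D_x.
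\end{equation}
The elements $\res D_x$ in this sum form a basis of $\Z[W_IuW_J]$.

\begin{Lemma}\label{lem:coset}
Let $a\in W_I$ and $b\in W_J$.
\begin{enumerate}\itemsep=0pt
\item[$1)$] Suppose that $W_I\cap uW_Ju^{-1}$ is trivial. Then $\res C_{aub}=C_auC_b$ and $\res D_{aub}=D_auD_b$. Consequently $d_{a'ub',aub}=d_{a',a}\,d_{b',b}$ for all $a'\in W_I$, $b'\in W_J$.
\item[$2)$] Suppose that $W_I\cap uW_Ju^{-1}=\{1,s\}$, where $su=ut$ for simple reflections $s$, $t$.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $as<a$ and $tb<b$, then $D_auD_b=-2\res D_{asub}$.
\item[$(b)$] If $as>a$ or $tb>b$, then $D_auD_b$ is a non-negative combination of the $\res D_x$, $x\in W_IuW_J$.
\item[$(c)$] If $as>a$ and $tb>b$, then $\res C_{aub}=C_auC_b$.
\end{enumerate}
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $P_I,P_J\supseteq B$ be the corresponding parabolic subgroups. Consider the multiplication map
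\[
\pi\colon Y=P_I\times^BBuB\times^BP_J/B\longrightarrow P_IuP_J/B.
\]
Put $H=P_I\cap uP_Ju^{-1}$ and $H_0=B\cap uBu^{-1}$. Let $r\in H$ act on $P_I\times P_J/B$ by $(g,g'B)\mapsto(gr^{-1},u^{-1}rug'B)$. The source and the target of $\pi$ are the quotients by $H_0$ and by $H$, so $\pi$ is a bundle with fibre $H/H_0$. By minimality, $u^{-1}$ preserves the signs of the roots of $W_I$, and $u$ preserves the signs of the roots of $W_J$. It follows that the roots of the connected group $H$ which are not roots of $H_0$ are the negative roots of $W_I\cap uW_Ju^{-1}$. Thus $\pi$ is an isomorphism in case (1) and a $\mathbb P^1$-bundle in case (2).

The variety $Y$ is stratified by the cells $Y_{a,b}=BaB\times^BBuB\times^BBbB/B$, of dimension $\ell(a)+\ell(u)+\ell(b)$. Let $\mathcal F_{a,b}$ be the intersection cohomology complex of $\overline{Y_{a,b}}$. It is the twisted product of $\IC_a$, the shifted constant sheaf on $BuB/B$, and $\IC_b$. Therefore $\pi_*\mathcal F_{a,b}$, extended by zero, has class $C_auC_b$ over $\Q$ and $D_auD_b$ over $\F_p$. Together with \eqref{eq:res}, this proves (1).

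(a) The group $H$ lies in the minimal parabolic subgroup of $s$, which stabilises $\overline{BaB}$ on the right. Likewise $u^{-1}Hu$ stabilises $\overline{BbB}$ on the left. So $\overline{Y_{a,b}}$ is a union of fibres. Its image is irreducible of dimension $\dim Y_{a,b}-1=\ell(asub)$ and contains the cell of $asub$. Hence $\mathcal F_{a,b}=\pi^*\IC_{asub}[1]$, and the claim follows from $\chi(\mathbb P^1)=2$.

(b) Here $\ell(aub)=\ell(a)+\ell(u)+\ell(b)$ (see \cite[Proposition~2.1.7]{GP}), so $\pi$ maps $Y_{a,b}$ isomorphically onto the cell of $aub$. In particular, the support of the simple perverse sheaf $\mathcal F=\mathcal F_{a,b}$ is not a union of fibres. The complex $\pi_*\mathcal F$ lies in perverse degrees $-1,0,1$. By \cite[4.2.4--4.2.6]{BBD}, the shifted pullbacks of its perverse cohomology sheaves in degrees $-1$ and $1$ are a subobject and a quotient of $\mathcal F$, respectively. They must therefore vanish, and $\pi_*\mathcal F$ is perverse.

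(c) The complex $\pi_*\mathcal F_{a,b}$ is self-dual, and $\overline{Y_{a,b}}$ maps isomorphically over the cell of $aub$. It suffices to show that the stalk at any $x\neq aub$ lies in degrees $<-\ell(x)$. This stalk is built from the groups $H^*_c(\pi^{-1}(x)\cap Y_{a',b'},\mathcal F_{a,b})$ with $(a',b')\neq(a,b)$. Consider a non-empty intersection and put $e=\dim Y_{a',b'}$. If $a's>a'$ or $tb'>b'$, the intersection is a point and $\ell(x)=e$, so the contribution lies in degrees $\leq-\ell(x)-1$. Otherwise $a'\neq a$ and $b'\neq b$, so the stalks of $\mathcal F_{a,b}$ along $Y_{a',b'}$ lie in degrees $\leq-e-2$. The intersection has dimension at most one, and $\ell(x)\leq e-1$ by the proof of (a). The contribution then lies in degrees $\leq-e\leq-\ell(x)-1$.
\end{proof}

Taking $W_I=S_n$, $W_J=\{1,s\}$, $u=1$ and $b=s$, we obtain
\begin{equation}\label{eq:D}
D_a(s-1)\geq0\quad\text{if }as>a,\qquad D_a(s-1)=-2D_a\quad\text{if }as<a.
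\end{equation}
By comparing ranks, the $D_a$ with $as<a$ form a basis of $\{h\mid hs=-h\}$, and so do the corresponding $C_a$. In particular, if $d_{x,y}\neq0$, then every right or left descent of $y$ is one of $x$.

Write the $p$-Kazhdan--Lusztig basis in the Kazhdan--Lusztig basis as ${}^pH_y=\sum_x{}^pm_{x,y}H_x$. The ${}^pm_{x,y}$ are Laurent polynomials with non-negative coefficients. Achar and Riche \cite[Theorem~2.2 and Remark~2.3(4)]{AR} proved that $[w:D_x]$ is the total dimension of the stalk at $ww_0$ of the parity sheaf of $xw_0$, where $w_0$ is the longest element. Comparing this with the same formula in characteristic zero gives
\begin{equation}\label{eq:AR}
d_{x,y}={}^pm_{yw_0,xw_0}(1).
\end{equation}

\begin{Lemma}\label{lem:seed}
There are $k$ and $\kappa,\kappa'\in S_k$ such that $d_{\kappa',\kappa}\neq0$, $s_{k-1}\kappa>\kappa$ and $s_{k-1}\kappa'<\kappa'$.
\end{Lemma}

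\begin{proof}
For each $p$ we have ${}^pH_y\neq H_y$ for some permutation $y$. This is due to Polo (see \cite[Section~3]{BT}). It also follows from \cite[Section~6]{W17}, since every prime divides a Fibonacci number. By \eqref{eq:AR} there are $x\neq y$ in some $S_{k-1}$ with $d_{x,y}\neq0$. Take $k$ minimal. The entry $k-1$ has different positions in $x$ and $y$, for otherwise we could delete it by Lemma~\ref{lem:coset}(1). Insert the entry $k$ at the same place in $x$ and $y$, between these two positions, and call the results $\kappa'$ and $\kappa$. Then $d_{\kappa',\kappa}=d_{x,y}$ by Lemma~\ref{lem:coset}(1). Exactly one of $\kappa'$, $\kappa$ has $s_{k-1}$ as a left descent, and it must be $\kappa'$.
\end{proof}

We fix $k$, $\kappa$ and $\kappa'$ from now on. For $z\in S_n$, $1\leq i<n$ and $b\in S_k$, define $z\circ_ib\in S_{n+k-2}$ as follows. Add $k-2$ to every entry of $z$. Then replace the two entries in positions $i$, $i+1$ by the word $b$, in which $k-1$ and $k$ are changed to the smaller and the larger of these two entries.

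Let $\theta_i$ be the linear operator on $\Z[S_n]$ with $\theta_i(D_a)=D_a(s_i-1)$ if $as_i>a$, and $\theta_i(D_a)=0$ otherwise. Its image lies in the span of the $D_a$ with $as_i<a$. By \eqref{eq:D}, it preserves the order $\geq$, and
\begin{equation}\label{eq:theta}
\theta_i(h)\geq h(s_i-1)\qquad\text{for all }h\geq0.
\end{equation}

\begin{Lemma}\label{lem:glue}
Suppose that $z\in S_n$ has an ascent at $i$ and $a\in S_n$ has a descent at $i$. Then
\[
d_{a\circ_i\kappa',\,z\circ_i\kappa}\geq[\theta_i(C_z):D_a].
\]
\end{Lemma}

\begin{proof}
In $S_{n+k-2}$, let $W_I\cong S_n$ permute $\{k-1,\dots,n+k-2\}$ and let $W_J\cong S_k$ permute $\{i,\dots,i+k-1\}$. Put $u=1\circ_i1$. We are in case (2) of Lemma~\ref{lem:coset}, with $s=s_i\in S_n$ and $t=s_{k-1}\in S_k$. We have $z\circ_i\kappa=zu\kappa$ and $a\circ_i\kappa'=asu\kappa'$. By part (c),
\[
\res C_{zu\kappa}=\sum_{a'}d_{a',z}\,D_{a'}uC_\kappa.
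\]
We expand each term in the basis $\res D_x$.

If $a's<a'$, then $D_{a'}uC_\kappa=-\frac12D_{a'}u(t-1)C_\kappa$. By \eqref{eq:KL}, the element $(t-1)C_\kappa$ is a non-negative combination of the $D_b$ with $tb<b$. So this term has non-negative coefficients by part (a).

If $a's>a'$, then $D_{a'}u(C_\kappa-D_{\kappa'})$ has non-negative coefficients by part (b), since $C_\kappa\geq D_{\kappa'}$. Finally, by part (a),
\[
D_{a'}uD_{\kappa'}=-\tfrac12D_{a'}(s-1)uD_{\kappa'}=\sum_{a''s<a''}[\theta_i(D_{a'}):D_{a''}]\res D_{a''su\kappa'}.
\]
Summing over $a'$ and using \eqref{eq:res} proves the lemma.
\end{proof}

We now iterate this construction. Let $\{i_1,i_1+1\},\dots,\{i_K,i_K+1\}$ be disjoint pairs of positions in $\{1,\dots,L\}$. If $z\in S_L$ has ascents at all $i_r$, let $z^\sharp\in S_{L+K(k-2)}$ be obtained by gluing in $\kappa$ at these pairs, in the given order. If $x\in S_L$ has descents at all $i_r$, define $x^\flat$ in the same way using $\kappa'$. The $L$ largest entries of $z^\sharp$ and $x^\flat$ form the patterns $z$ and $x$, so both operations are injective.

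\begin{Theorem}\label{thm:path}
Let $x_0,\dots,x_K\in S_L$. Suppose that, for each $r$, the permutations $x_0$ and $x_{r-1}$ have an ascent at $i_r$, while $x_r$ and $x_K$ have a descent at $i_r$. Then
\[
d_{x_K^\flat,\,x_0^\sharp}\geq\prod_{r=1}^K\mu(x_r,x_{r-1}).
\]
\end{Theorem}

\begin{proof}
Let $z_r\in S_{L+r(k-2)}$ be obtained from $x_0$ by gluing in $\kappa$ at the first $r$ pairs. Let $S_L$ act on the $L$ largest values. Gluing $\kappa'$ into any element of $S_L$ at the first $r$ pairs always lands in the same coset $S_Lv_r$, where we take $v_r$ minimal. Define a linear map $\rho_r$ to $\Z[S_L]$ by $\rho_r(D_{av_r})=D_a$ and $\rho_r(D_w)=0$ for $w\notin S_Lv_r$. We prove by induction that
\begin{equation}\label{eq:induction}
\rho_r(C_{z_r})\geq M_rC_{x_r},\qquad M_r=\prod_{j=1}^r\mu(x_j,x_{j-1}).
\end{equation}
This is trivial for $r=0$. For $r=K$, the coefficient of $D_{x_K}$ gives the theorem, since $x_K^\flat=x_Kv_K$.

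Let $r<K$ and $i=i_{r+1}$. After $r$ gluings, the pair $\{i,i+1\}$ occupies some adjacent positions $\{j,j+1\}$. We have $v_rs_j=s_iv_r$, the permutation $z_r$ has an ascent at $j$, and $z_{r+1}=z_r\circ_j\kappa$. Also $(av_r)\circ_j\kappa'=av_{r+1}$ whenever $a\in S_L$ has a descent at $i$. For all other $a$, the element $D_{av_r}$ does not occur in the image of $\theta_j$. So Lemma~\ref{lem:glue} gives
\[
\rho_{r+1}(C_{z_{r+1}})\geq\rho_r\theta_j(C_{z_r}).
\]
Restriction to $S_Lv_r$ commutes with right multiplication by $s_j$. By Lemma~\ref{lem:coset}(1) and \eqref{eq:res}, the maps $\rho_r\theta_j$ and $\theta_i\rho_r$ therefore agree on each $D_{av_r}$. On any other $D_w$, the first is non-negative and the second vanishes. Hence
\[
\rho_r\theta_j(C_{z_r})\geq\theta_i\rho_r(C_{z_r})\geq M_r\theta_i(C_{x_r})\geq M_rC_{x_r}(s_i-1)\geq M_{r+1}C_{x_{r+1}},
\]
where the last three steps use \eqref{eq:induction}, \eqref{eq:theta} and \eqref{eq:KL}.
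\end{proof}

\begin{Example}\label{ex:four}
McLarnan and Warrington \cite[Theorem~1]{MW} showed that $\mu(x_1,x_0)=4$ for the permutations $x_0=[9467182350]$ and $x_1=[4321098765]$ of $\{0,\dots,9\}$. Theorem~\ref{thm:path} applies with $K=1$ and $i_1=2$. Hence for every $p$ some decomposition number is at least $4$.
\end{Example}

\section{Bubble sort and pattern embeddings}\label{sec:patterns}

Each step of a path costs $k-2$ extra letters in Theorem~\ref{thm:path}. We therefore need edges of the $W$-graph which change many entries at once. We obtain them from one family of patterns. For $l\geq2$ put
\[
\alpha_l=[1,\,l+1,\dots,2l-1,\,2,\dots,l,\,2l],\qquad\beta_l=[l+1,\dots,2l,\,1,\dots,l].
\]

\begin{Lemma}\label{lem:pattern}
Suppose that $x,y\in S_n$ agree outside a set of $2l$ positions, on which they have the patterns $\alpha_l$ and $\beta_l$ respectively. If $\ell(y)-\ell(x)=2l-1$, then $\mu(x,y)=1$.
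\end{Lemma}

\begin{proof}
The permutations $w_0\beta_l$ and $w_0\alpha_l$ decrease on each half. Their Schubert varieties are the preimages of the point $E=\langle e_1,\dots,e_l\rangle$ and of the variety $\{V\mid\dim(V\cap E)\geq l-1\}$ in the Grassmannian $\mathrm{Gr}(l,2l)$. Near $E$, the latter is the variety of $l\times l$ matrices of rank at most one. It has dimension $2l-1$ and a small resolution with fibre $\mathbb P^{l-1}$ over the origin. Hence $P_{w_0\beta_l,w_0\alpha_l}=1+q+\dots+q^{l-1}$. It follows that $\alpha_l<\beta_l$, with length difference $2l-1$, and $\mu(\alpha_l,\beta_l)=\mu(w_0\beta_l,w_0\alpha_l)=1$ by \cite[Corollary~3.2]{KL79}.

Since the length differences agree, $[\alpha_l,\beta_l]$ interval pattern embeds into $[x,y]$ by \cite[Lemma~2.1]{WY}. Then $P_{x,y}=P_{\alpha_l,\beta_l}$ by \cite[Corollary~6.3]{WY}.
\end{proof}

The \emph{code} of $\sigma\in S_M$ is the sequence $c_i=\#\{j>i\mid\sigma(j)<\sigma(i)\}$. Every sequence with $0\leq c_i\leq M-i$ is the code of a unique permutation. Its sum is $\ell(\sigma)$, its zeros mark the right-to-left minima, and $\sigma$ has a descent at $i$ if and only if $c_i>c_{i+1}$. We write $a_+=\max(a,0)$.

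We use $\sigma\oplus\tau$ for the concatenation of $\sigma$ and $\tau$ in which the entries of $\tau$ are shifted above those of $\sigma$, and $\sigma\ominus\tau$ for the one in which the entries of $\sigma$ are shifted above those of $\tau$. Put $\tau^\circ=w_0\tau w_0$, and let $1_r$ be the identity of $S_r$.

\begin{Lemma}\label{lem:bubble}
Let $\sigma',\tau'\in S_{M-1}$ have codes with the same number of zeros. Let $\sigma,\tau\in S_M$ have the codes obtained from these by replacing each entry $c$ with $(c-1)_+$ and putting a zero in front. Put
\[
x=1_1\oplus(\sigma'\ominus\tau'^\circ)\oplus1_1,\qquad y=\sigma\ominus\tau^\circ.
\]
Then $\mu(x,y)=1$.
\end{Lemma}

\begin{proof}
We first check that $\sigma$ arises from $\sigma'$ by a pass of bubble sort (compare \cite[Section~5.2.2]{Kn}). Write $\sigma'$ in positions $2,\dots,M$. Let its right-to-left minima be $a_1<\dots<a_{l-1}$, in positions $j_2<\dots<j_l=M$. Put $j_1=1$ and $a_l=M$. Define $\tilde\sigma\in S_M$ by placing $a_e$ in position $j_e$ for all $e$ and keeping the other entries of $\sigma'$.

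For $e<l$, the entry $a_e$ is the smallest entry of $\sigma'$ after position $j_e$. So the code of $\tilde\sigma$ vanishes at every $j_e$. If $j_e<i<j_{e+1}$, the set of entries after position $i$ loses $a_e$, which is smaller than the entry in position $i$, and gains $M$. So the code at $i$ drops by one. Hence $\tilde\sigma=\sigma$.

It follows that the first halves of $x$ and $y$ agree outside $j_1,\dots,j_l$. In these positions they read
\[
1,\,M+a_1,\dots,M+a_{l-1}\qquad\text{and}\qquad M+a_1,\dots,M+a_{l-1},\,2M.
\]
Conjugation by $w_0$ exchanges the roles of $(\sigma,\sigma')$ and $(\tau,\tau')$. So the second halves have the symmetric description, with the same $l$. Thus $x$ and $y$ agree outside $2l$ positions, where their patterns are $\alpha_l$ and $\beta_l$. Finally $\ell(\sigma')-\ell(\sigma)=\ell(\tau')-\ell(\tau)=M-l$, so
\[
\ell(y)-\ell(x)=M^2-(M-1)^2-2(M-l)=2l-1.
\]
Now Lemma~\ref{lem:pattern} applies.
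\end{proof}

\begin{Example}
If $\sigma'=\tau'=[3142]$, then $\sigma=\tau=[13245]$ and $l=3$. We obtain
\[
x=[\mathbf1,8,\mathbf6,9,\mathbf7,\mathbf4,2,\mathbf5,3,\mathbf{10}],\qquad
y=[\mathbf6,8,\mathbf7,9,\mathbf{10},\mathbf1,2,\mathbf4,3,\mathbf5],
\]
of lengths $22$ and $27$. The patterns $\alpha_3$ and $\beta_3$ are shown in bold.
\end{Example}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $K,R\geq1$ and $m=(R+4)K$. Let $\mathcal C$ be the set of sequences of length $m$ of the form
\[
c=(\underbrace{0,\dots,0}_K,\ K,0,K-1,0,\dots,1,0,\ \pi_1,\dots,\pi_R,\ \underbrace{0,\dots,0}_K),
\]
where each $\pi_j$ is a rearrangement of $1,\dots,K$. For $0\leq r\leq K$, let $\sigma_r(c)\in S_{m-r}$ have code $((c_i-K+r)_+)_{r<i\leq m}$. This is a valid code because of the final $K$ zeros. For $c,c'\in\mathcal C$ put
\[
x_r=1_r\oplus\bigl(\sigma_r(c)\ominus\sigma_r(c')^\circ\bigr)\oplus1_r\in S_{2m}.
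\]
The codes of $\sigma_r(c)$ and $\sigma_r(c')$ are rearrangements of each other. So Lemma~\ref{lem:bubble}, applied in a parabolic subgroup, gives $\mu(x_r,x_{r-1})=1$ for $1\leq r\leq K$.

Put $i_r=K+2r-1$. Then $c_{i_r}=K+1-r$ and $c_{i_r+1}=0$, so $x_j$ has a descent at $i_r$ if and only if $j\geq r$. Theorem~\ref{thm:path} therefore gives $d_{x_K^\flat,x_0^\sharp}\neq0$. Now $x_0=\beta_m$ does not depend on $(c,c')$, whereas $x_K$ determines $(c,c')$. Hence, with $N=(2R+k+6)K$, the permutation $y=\beta_m^\sharp\in S_N$ has $d_{x,y}\neq0$ for at least $(K!)^{2R}$ elements $x$.

Left multiplication by $w_0$ preserves $\mu$ and exchanges ascents with descents. So Theorem~\ref{thm:path} also applies to the path $w_0x_K,\dots,w_0x_0$, with positions $i_K,\dots,i_1$. This gives at least $(K!)^{2R}$ elements $x=(w_0x_K)^\sharp$ with $d_{y,x}\neq0$, where now $y=(w_0\beta_m)^\flat$.

For large $n$, take $R=\lceil\log n\rceil$ and $K=\lfloor n/(2R+k+6)\rfloor$. Then $S_N\subseteq S_n$ and $2RK=n-O(n/\log n)$. Therefore
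\[
\log\bigl((K!)^{2R}\bigr)\geq2RK(\log K-1)\geq n\log n-n\log\log n-O(n).
\]
This is the required bound. Since $d_{y,y}=1$, the remaining finitely many $n$ are covered by enlarging $\gamma$.
\end{proof}

\section{Tableaux and right cells}\label{sec:RS}

We use row insertion to define the symbols $P(w)$ and $Q(w)$. The following lemma is the analogue for decomposition numbers of a result of Jensen \cite{Je} on the $p$-Kazhdan--Lusztig basis.

\begin{Lemma}\label{lem:star}
If $P(x)=P(y)$, then $d_{x,y}$ depends only on $Q(x)$ and $Q(y)$.
\end{Lemma}

\begin{proof}
Let $s$, $t$ be adjacent simple reflections. If $sw<w$ and $tw>w$, let $w^*$ be the unique element of $\{sw,tw\}$ with $tw^*<w^*$ and $sw^*>w^*$. These star operations preserve $Q$ symbols and carry right cells to right cells. They connect any two right cells of the same shape (see \cite[Sections~4--5]{KL79} and \cite{Ar}). So it suffices to prove that $d_{x^*,y^*}=d_{x,y}$.

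Let $E_s=\{h\mid sh=-h\}$, define $E_t$ similarly, and put $E=E_s\cap E_t$. Since $(s-1)(t-1)(s-1)=(s-1)+C_{sts}$, and symmetrically, left multiplication by $t-1$ and by $s-1$ gives mutually inverse maps between $E_s/E$ and $E_t/E$. By \eqref{eq:D}, both have non-negative integer matrices in the bases $D_w$, so these are permutation matrices. Restrict to the coset $\langle s,t\rangle w$ using Lemma~\ref{lem:coset}(1). As $D_a=C_a$ in $S_3$, we see that $D_{w^*}$ occurs in $(t-1)D_w$. Hence $(t-1)D_w\equiv D_{w^*}$ modulo $E$. The same holds for the $C_w$, and the claim follows.
\end{proof}

Number the boxes of a partition $\la$ column by column from left to right, going upwards in each column. For a standard tableau $T$ of shape $\la$, let $w_T(i)$ be the number of the box containing $i$. Then $w_T^{-1}$ is the column reading word of $T$. So $Q(w_T)=T$, and $P(w_T)$ depends only on $\la$. The $w_T$ thus form a right cell, and by Lemma~\ref{lem:star} we may work in this cell.

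The first step of the next proof plays the role of the embedding of \cite{LM}: it places a whole coset of a parabolic subgroup inside the cell.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\gamma_0$ be a constant for part (1), and put $\varphi(a)=a/\log(a+1)$, an increasing function. Let $A_1,A_2,\dots$ be the sizes of the non-empty antidiagonals $\{(i,j)\in\la\mid i+j=e+1\}$, $e=1,2,\dots$. Fill the antidiagonals with consecutive blocks of integers, in any order within each antidiagonal. Every such filling $T$ is standard, and the corresponding $w_T$ form a coset of $S_{A_1}\times S_{A_2}\times\cdots$. By Lemma~\ref{lem:coset}(1) and part (1), there is $y$ in this coset such that the number $\mathcal N$ of $x$ in the cell with $d_{x,y}\neq0$ satisfies the first of the inequalities
\begin{equation}\label{eq:anti}
\mathcal N\geq\gamma_0^{-n}\prod_e\varphi(A_e)^{A_e},\qquad f^\la\geq\prod_eA_e!.
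\end{equation}
The same argument applies to $d_{y,x}$. It remains to compare the two quantities.

For a box $\xi=(i,j)$ let $\delta(\xi)=\min(i,j)$, and let $r(\xi)$ be the place of $\xi$ in its antidiagonal, counted from the bottom. If $\delta(i,j)>a$, then the boxes $(i-a+e,j-e)$ with $0\leq e\leq a$ lie in $\la$, so $r(i-a,j)>a$. Hence $\#\{\xi\mid r(\xi)>a\}\geq\#\{\xi\mid\delta(\xi)>a\}$ for all $a\geq0$. By \eqref{eq:anti},
\begin{equation}\label{eq:delta}
\mathcal N\geq\gamma_0^{-n}\prod_\xi\varphi(\delta(\xi)),\qquad f^\la\geq\prod_\xi\delta(\xi).
\end{equation}

For an upper bound on $f^\la$, split $\la$ into the arms $\{(a,j)\mid j\geq a\}$ and the legs $\{(j,a)\mid j>a\}$. Give the $a$-th arm and the $a$-th leg the probability $1/(\gamma_1a\log^2(a+1))$ each, where $\gamma_1=2\sum_{a\geq1}1/(a\log^2(a+1))$. A standard tableau is determined by the word recording the arm or leg of each entry. For the product measure, all these words have the same probability, which is therefore at most $1/f^\la$. That is,
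\[
f^\la\leq\gamma_1^n\prod_\xi\delta(\xi)\log^2(\delta(\xi)+1).
\]
With \eqref{eq:delta}, this gives $\mathcal N\geq f^\la(\gamma_0\gamma_1)^{-n}\prod_\xi\log^{-3}(\delta(\xi)+1)$. By the inequality of arithmetic and geometric means and \eqref{eq:delta},
\[
\prod_\xi\log(\delta(\xi)+1)\leq\Bigl(1+\frac1n\sum_\xi\log\delta(\xi)\Bigr)^n\leq\Bigl(1+\frac1n\log f^\la\Bigr)^n.
\]
So we may take $\gamma=\max(1,\gamma_0,\gamma_1)$.
\end{proof}

We turn to Theorem~\ref{thm:typical}. For a word $\omega$ in the non-negative integers, let $\st(\omega)$ be the permutation with the same relative order, where equal letters receive decreasing values from left to right. If $\omega_i+1$ is the column of $i$ in $T$, then $\st(\omega)=w_T$. The words arising from tableaux in this way are the \emph{lattice words}: for each $a$, every prefix contains at least as many letters $a$ as $a+1$. The content of the word determines the shape.

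Using Example~\ref{ex:four}, fix $\eta,\eta'\in S_h$ with $d_{\eta',\eta}\geq4$. Put $g=2h+2$. We consider words in the alphabet $\{0,\dots,g^\nu-1\}$, and write each letter with $\nu$ digits in base $g$. For a string $\epsilon$ of fewer than $\nu$ digits, take the letters of $\omega$ which begin with $\epsilon$, and let $\omega^\epsilon$ be the word formed by their next digits. The family $(\omega^\epsilon)$ determines $\omega$. (It is known as the wavelet tree of $\omega$ \cite{GGV}.)

Cut each $\omega^\epsilon$ from the left into blocks of length $h$, discarding the remainder. Call a block \emph{good} if it equals $(2\eta(1),\dots,2\eta(h))$. To \emph{flip} a good block is to permute the $h$ corresponding letters of $\omega$ among their positions, so that the block becomes $(2\eta'(1),\dots,2\eta'(h))$.

A flip in $\omega^\epsilon$ changes no other word of the family. Indeed, the letters moved all begin with $\epsilon$, so the words for other strings of at most the same length are unaffected. They also have distinct next digits and are consecutive among the letters beginning with $\epsilon$, so the words for longer strings are unaffected. Thus any set of good blocks can be flipped, and distinct sets give distinct words.

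\begin{Lemma}\label{lem:flip}
Let $\omega'$ be obtained from $\omega$ by flipping $j$ good blocks. Then $d_{\st(\omega'),\st(\omega)}=(d_{\eta',\eta})^j$. If $\omega$ is a lattice word, so is $\omega'$.
\end{Lemma}

\begin{proof}
We prove the formula by induction on $\nu$, the case $\nu=0$ being trivial. Let $W_I$ permute the values of $\st(\omega)$ within each of the intervals determined by the first digit. Let $W_J$ permute the positions within each good block of $\omega^\varnothing$. Then $\st(\omega)$ and $\st(\omega')$ lie in the same double coset $W_IuW_J$. Since the digits in a good block are distinct, we are in case (1) of Lemma~\ref{lem:coset}. Write $\st(\omega)=aub$ and $\st(\omega')=a'ub'$. The factors of $b$ and $b'$ are the patterns of the good blocks. So $d_{b',b}$ has one factor $d_{\eta',\eta}$ for each flipped block of $\omega^\varnothing$. The factors of $a$ and $a'$ are the standardisations of the subwords with a given first digit. The induction hypothesis applies to these after deleting that digit, and the formula follows.

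For the second claim, consider one flip in $\omega^\epsilon$, and let $a$ be one of the letters involved. Its digit after $\epsilon$ is even and lies between $2$ and $g-2$. Hence $a\pm1$ also begins with $\epsilon$, and its next digit is either odd or equal to that of $a$. So $a\pm1$ is not among the $h$ letters involved, and therefore does not occur between the first and the last of them. The flip thus preserves the subword on any two consecutive letters of the alphabet.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Choose $\nu$ with $3\sqrt n\leq g^\nu<3g\sqrt n$. Let $Z$ be the number of good blocks of a uniformly random word of length $n$. For each $0\leq j<\nu$, the words $\omega^\epsilon$ with $\epsilon$ of length $j$ have at least $n/h-g^\nu\geq n/(2h)$ blocks in total, once $n$ is large. Given the first $j$ digits of all letters, these blocks are good independently, each with probability $g^{-h}$. Since $\nu\geq\log n/(2\log g)$, there is $c>0$ such that
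\[
\mathbb E\bigl[2^{-Z}\bigr]\leq\bigl(1-\tfrac12g^{-h}\bigr)^{\nu n/(2h)}\leq n^{-2cn}.
\]
Call a word \emph{bad} if $2^{Z-1}<n^{cn}$. By Markov's inequality, there are at most $2n^{-cn}(3g\sqrt n)^n$ bad words.

Now let $y\in S_n$ be uniformly random, and let $\omega$ be the lattice word of $Q(y)$. The number of columns of $Q(y)$ is the length of a longest increasing subsequence of $y$. It is at least $l=\lceil3\sqrt n\rceil$ with probability at most $\binom nl/l!\leq(\mathrm e^2/9)^l$. So, with probability tending to $1$, the letters of $\omega$ lie in our alphabet. Each tableau is the $Q$ symbol of at most $\sqrt{n!}$ permutations. Hence the probability that $\omega$ is a bad word is at most
\[
\frac{2n^{-cn}(3g\sqrt n)^n}{\sqrt{n!}}\leq2\bigl(3g\sqrt{\mathrm e}\bigr)^nn^{-cn},
\]
which tends to $0$.

Suppose that $\omega$ is not bad. There are at least $2^{Z-1}\geq n^{cn}$ sets of at least $Z/2$ good blocks. By Lemma~\ref{lem:flip}, each gives a different tableau $T$ of the same shape with $d_{w_T,w_{Q(y)}}\geq4^{Z/2}\geq n^{cn}$. Lemma~\ref{lem:star} transfers this to the right cell of $y$. For $d_{y,x}$, exchange $\eta$ and $\eta'$ in the definitions of good blocks and flips.
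\end{proof}

\section{Applications}\label{sec:applications}

For a partition $\la$ of $n$, put
\[
F(\la)=f^\la\bigl(\gamma\,(1+\tfrac1n\log f^\la)\bigr)^{-3n}.
\]
There are $\mathrm e^{O(\sqrt n)}$ partitions of $n$ and $\sum_\la(f^\la)^2=n!$, so $\max_\la F(\la)=(n!)^{1/2-o(1)}$. Since $d_{x,y}=d_{x^{-1},y^{-1}}$, Theorems~\ref{thm:main} and~\ref{thm:typical} hold for left cells too. In statements which do not mention a prime, we take $p=2$.

\subsection{Components of associated varieties}

Let $L_y$ be the simple $\mathfrak{sl}_n(\C)$-module with highest weight $-y\rho-\rho$, where $\rho$ is the half sum of the positive roots. Under localisation it corresponds to $\IC_y(\C)$. Its associated variety $V(L_y)$ is the image of the characteristic variety under the moment map \cite{BB}. Writing $\mathfrak n$ for the strictly upper triangular matrices, this means that
\[
V(L_y)=\bigcup_{m_{x,y}\neq0}\mathcal V_x,\qquad\mathcal V_x=\overline{B\cdot(\mathfrak n\cap x\mathfrak nx^{-1})}.
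\]
Let $\mathcal O_\la$ be the nilpotent orbit of Jordan type $\la$. Its \emph{orbital varieties} are the closures of the $f^\la$ components of $\mathcal O_\la\cap\mathfrak n$. They are the $\mathcal V_x$ with $x$ of shape $\la$, and $\mathcal V_x=\mathcal V_{x'}$ if and only if $P(x)=P(x')$ \cite{St}. If $y$ has shape $\la$, the irreducible components of $V(L_y)$ are the $\mathcal V_x$ with $x$ of shape $\la$ and $m_{x,y}\neq0$ (see \cite{BB,J} and \cite[Section~1]{W15}). In particular there are at most $f^\la$ of them. The elements of a left cell have distinct $P$ symbols, so \eqref{eq:VW} and our two theorems give the following.

\begin{Corollary}\label{cor:AV}\leavevmode
\begin{enumerate}\itemsep=0pt
\item[$1)$] The largest number of components of the characteristic variety of $\IC_y(\C)$, for $y\in S_n$, is $(n!)^{1-o(1)}$.
\item[$2)$] For every $\la$ there is $y$ such that at least $F(\la)$ of the $f^\la$ orbital varieties of $\mathcal O_\la$ are components of $V(L_y)$. The largest number of components of $V(L_y)$, for $y\in S_n$, is $(n!)^{1/2-o(1)}$.
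\item[$3)$] For a proportion of $y\in S_n$ tending to $1$, the variety $V(L_y)$ has at least $n^{cn}$ components.
\end{enumerate}
\end{Corollary}

Thus the conjecture of Borho--Brylinski and Joseph fails for almost every $L_y$, and the logarithm of the number of components typically has the largest possible order, namely $n\log n$.

\subsection{Transition matrices for Specht modules}

A left cell of shape $\la$ affords the Specht module $S^\la$ with its Kazhdan--Lusztig basis. By Kashiwara and Tanisaki \cite{KT}, the matrix expressing this basis in the Springer basis is $(m_{x,y})$, restricted to the cell. By Jensen \cite{Je}, the $p$-Kazhdan--Lusztig basis also induces a basis of $S^\la$, and its matrix in the Kazhdan--Lusztig basis is the restriction of $({}^pm_{x,y})$ (see also \cite[Section~4.3]{LM}). Examples where these matrices differ from the identity were given in \cite{LM,W15}.

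Multiplication by $w_0$ permutes the left cells. So \eqref{eq:VW} and \eqref{eq:AR} turn Theorems~\ref{thm:main} and~\ref{thm:typical} into the following statement.

\begin{Corollary}\label{cor:specht}
Consider either of the two transition matrices above, indexed by the standard tableaux of shape $\la$.
\begin{enumerate}\itemsep=0pt
\item[$1)$] For every $\la$, the matrix has a row and a column with at least $F(\la)$ non-zero entries each.
\item[$2)$] Let $T$ be the $P$ symbol of a uniformly random element of $S_n$. With probability tending to $1$, both the row and the column of $T$ contain at least $n^{cn}$ entries which are at least $n^{cn}$. Here Laurent polynomials are evaluated at $1$.
\end{enumerate}
\end{Corollary}

In the Hecke algebra itself, Theorem~\ref{thm:main}(1) shows that for every prime $p$ some ${}^pH_y$ involves $(n!)^{1-o(1)}$ Kazhdan--Lusztig basis elements.

\begin{Remark}
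By \cite[Theorem~B]{FGMRZ}, the restriction of $(m_{x,y})$ to a cell of shape $\la$ also expresses the dual canonical basis in the Mirkovi\'c--Vilonen basis, in the weight space $(1,\dots,1)$ of the simple $GL_n(\C)$-module of highest weight $\la$. So Corollary~\ref{cor:specht} applies to this change of basis as well.
\end{Remark}

\end{document}
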